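# An explicit formula for Gauss sums of every prime power order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stickelberger's theorem determines the $n$-th power of a Gauss sum of order $n$, but not the sum itself. The missing root of unity was found by Gauss for $n=2$ and by Matthews for $n=3,4$. We determine it for every prime power $n$. The Gauss sum is a product of principal fractional powers of the conjugates of the modulus, multiplied by a root of unity given by a Wilson-type product over the lattice points of explicit parallelotopes. Arbitrary orders reduce to prime power orders through Jacobi sums.

## 1. Introduction

### The problem and previous results

Put $e(x)=e^{2\pi ix}$. Let $\chi$ be a character of order $n$ modulo a prime $p$. The $n$-th power of $\sum_x\chi(x)e(x/p)$ is known in terms of the factorization of $p$ in $\mathbb Z[e(1/n)]$. The problem of the *determination of Gauss sums* is to say which $n$-th root the sum is. It goes back to Gauss and Kummer; see [C, BE2].

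- Gauss solved the case $n=2$.
- Matthews [M] solved the cases $n=3,4$, proving conjectures of Cassels, McGettrick and Loxton [C, L]. His proofs use elliptic curves with complex multiplication. Ito [I] studied further product formulas for $n=3$. Orders $6$ and $12$ follow by means of Jacobi sums.
- The evaluations for $n=8$ and $n=16$ leave signs undetermined [BE1, BE2].
- For $n=5$, Grant [G] found a genus two analogue of the product formula of Eisenstein that underlies Matthews' work, and a proof of quintic reciprocity.
- There are evaluations over special non-prime fields, such as the semiprimitive and index two cases [BEW, YX].

Stickelberger's congruence and the Gross–Koblitz formula are $p$-adic, and do not locate the sum in $\mathbb C$. To my knowledge, no analogue of the formulas of Gauss and Matthews was known for any order not dividing $12$.

### The formula

Let $n\ge3$ be a power of a prime $\ell$. Put
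$$\zeta=e(1/n),\qquad K=\mathbb Q(\zeta),\qquad \mathcal O=\mathbb Z[\zeta],\qquad \lambda=1-\zeta^{n/\ell}.$$
For $a\in(\mathbb Z/n)^\times$, let $\sigma_a$ be the automorphism $\zeta\mapsto\zeta^a$, and let $a'$ be the inverse of $a$. Products $\prod_a$ run over $(\mathbb Z/n)^\times$. For $c\in\mathcal O$ prime to $\ell$, let $\chi_c$ be the $n$-th power residue symbol modulo $c$, and put
$$g_k(c)=\sum_{x\bmod c}\chi_c(x)^k\,e(\operatorname{Tr}(x/c))\qquad(1\le k<n).$$
We normalize the modulus by the conditions
$$c\equiv1\pmod{\lambda^2},\qquad \operatorname{Re}\sigma_a(c)>1\ \text{ for all }a,\qquad \mathbb Q(c)=K. \tag{H}$$
Corollaries 2 and 3 pass from such moduli to general primes.

Index the coordinates of $\mathbb R^n$ by $\mathbb Z/n$, and write $\nu(\zeta)=\sum_j\nu_j\zeta^j$. Let $C$ be the integer circulant matrix
$$C_{ij}=\tfrac1n\operatorname{Tr}\big((c-1)\zeta^{j-i}\big).$$
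Let $H\subset\mathbb Z/n$ be the subgroup of order $\ell$. Call a set $I\subset\mathbb Z/n$ *admissible* if it contains no coset of $H$. For admissible $I$, let $P_I$ be the set of $\nu\in\mathbb Z^n$ of the form
$$\nu=\theta+C\beta,\qquad(\theta_j,\beta_j)\in\begin{cases}[-\frac12,\frac12)\times\{0\}&(j\notin I),\\ \{\frac12\}\times[0,1)&(j\in I).\end{cases}\tag{1}$$

Choose a set $\mathcal R$ of representatives for the nonempty admissible sets modulo translation, and form the product
$$\prod_{I\in\mathcal R}\Big(\prod_{\nu\in P_I}\nu(\zeta)\prod_{\nu\in P_{-I}}\nu(\zeta)\Big).\tag{2}$$
If $c$ is prime, let $\gamma(c)$ be the $n$-th root of unity congruent to (2) modulo $c$.

More generally, let $(c)=\mathfrak p_1\cdots\mathfrak p_r$ be squarefree. Assign each factor of (2) to the first $\mathfrak p_i$ that does not divide it. Let $\gamma_i\in\mu_n$ be congruent modulo $\mathfrak p_i$ to the product of the factors assigned to $\mathfrak p_i$, and put $\gamma(c)=\gamma_1\cdots\gamma_r$. The proof shows that these definitions make sense.

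**Theorem 1.** *Let $c$ satisfy* (H) *and let $(c)$ be a product of $r$ distinct primes. Then for $1\le k<n$,*
$$\boxed{\;g_k(c)=(-1)^r\,\chi_c(-n^2)^{-k}\,\gamma(c)^k\prod_a\sigma_a(c)^{\,1-\{ka'/n\}}\;}$$
*where $\{\cdot\}$ is the fractional part and all powers are principal values.*

When $n$ is prime, one can take for $\mathcal R$ the nonempty proper subsets with sum $0$. Then (2) is the square of $\prod_{I\in\mathcal R}\prod_{\nu\in P_I}\nu(\zeta)$. The factor $\gamma$ plays the part of $(\frac{p-1}2)!$ in Matthews' quartic formula. As there, the result is an exact identity and not a fast algorithm.

**Corollary 2.** *For each prime power $n\geq 3$ there is a finite set $\mathcal Q_n$ of primes of $\mathcal O$ with the following property. For every prime $\mathfrak p\nmid n$ there is $\mathfrak q\in\mathcal Q_n$, different from $\mathfrak p$, such that $\mathfrak{pq}$ has a generator satisfying* (H). *Thus Theorem 1 evaluates the Gauss sums at all primes $\mathfrak p\nmid n$ in terms of finitely many constants, the Gauss sums at the primes of $\mathcal Q_n$.*

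For principal primes and prime order, no constants are needed.

**Corollary 3.** *Let $n$ be an odd prime, and let $\mathfrak p$ be a principal prime above $p\equiv1\pmod n$. There are a generator $\pi$ of $\mathfrak p$ and a prime element $\varrho$ of $\mathbb Z[\zeta+\zeta^{-1}]$ such that Theorem 1 applies to $\pi\varrho$, and*
$$g_k(\pi)=\chi_\pi(\varrho)^{-k}\chi_\varrho(\pi)^{-k}\,N_{K/\mathbb Q}(\varrho)^{-1/2}\,g_k(\pi\varrho).$$

This covers every $p\equiv 1\pmod n$ for $n=5,7,11,13,17,19$, since these fields have class number one.

A character of arbitrary order is a product of characters of coprime prime power orders. Its Gauss sum is the product of their Gauss sums divided by a Jacobi sum. Jacobi sums are values of known Hecke characters [W]. With the Hasse–Davenport lifting relation [BEW, Ch. 11], this classical reduction carries the determination to every order.

### The method

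Asai [A] studies a Lagrange resolvent of elliptic division values by dividing it by a canonical radical. The quotient is Galois invariant, it is integral by a local argument, and complex conjugation constrains it further. He remarks in [A, §I.6.1] that an independent proof of his rationality theorem would give the Cassels–Matthews formula.

For general $n$ there is no suitable elliptic curve. Our proof has three similar steps, over $\mathbb C(t)$. We deform the division equation of a torus, and divide a ratio of determinants of resolvents by an explicit radical. A power of the quotient is a rational function of $t$. It has no zeros or poles in $\mathbb C\setminus\{\pm1\}$, and it has absolute value $1$ on $(-1,1)$. So it is constant. At $t=0$ the quotient contains the Gauss sum, and as $t\to1$ it tends to $1$.

The use of determinants for Gauss sums goes back to Schur and to Matthews. Parallelotope systems of residues occur in the proofs of reciprocity laws by Kubota [K] and Hill [Hi]. The basis in §3 is modelled on the one-variable bases of Takenaka–Malmquist and Clark [Cl].

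## 2. Gauss sums as determinants

Let $G$ be cyclic of order $n$ with generator $X$. Consider finite $G$-sets $Y$ with one fixed point $0$ and with $G$ acting freely elsewhere. A function on $Y$ has *weight* $k$ if $f(Xy)=\zeta^kf(y)$. Choose representatives $S$ of the free orbits. As coordinates on the functions of weight $k$, use the values on $S$ if $k\not\equiv0$, and on $S\cup\{0\}$ if $k\equiv0$.

Let $(Y,S)$ and $(Y',S')$ be two such sets. Let $U$ be an invertible matrix indexed by $Y\times Y'$ that is *invariant*, meaning $U(Xy,Xy')=U(y,y')$. Let $D_k(U)$ be the determinant of the map it induces in weight $k$. For $k\not\equiv0$ this is a determinant of resolvents, and we put
$$D_k(U)=\det\Big(\sum_{i\bmod n}\zeta^{ki}U(s,X^is')\Big)_{s\in S,\,s'\in S'},\qquad\Delta_k(U)=\frac{D_k(U)}{D_0(U)}.$$

The quantity $\Delta_k$ is multiplicative and does not depend on the orderings of $S$ and $S'$. Changing representatives multiplies it by an $n$-th root of unity. If $U$ is unitary, then $|\Delta_k(U)|=1$.

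Suppose $U$ is block diagonal and $G$ permutes some of the blocks freely. Those blocks contribute the same factor to every $D_k$, provided $S$ and $S'$ are taken from the same representative blocks. When $(Y,S)=(Y',S')$ this proviso is unnecessary, since $D_k$ is then independent of $S$.

Now let $(c)=\mathfrak p_1\cdots\mathfrak p_r$ be squarefree, prime to $\ell$, and of norm $N$. Let $\psi$ be an additive character of $\mathcal O/c$ that is nontrivial on each factor $\mathcal O/\mathfrak p_i$. Put
$$F(x,y)=N^{-1/2}\psi(xy),$$
with $X$ acting by $\zeta$ on rows and by $\zeta^{-1}$ on columns. For representatives $S,S'$, define $\gamma(S,S')$ from the product $\prod_Ss\prod_{S'}s'$ by the rule following (2).

**Lemma 4.** *For $1\le k<n$,*
$$\Delta_{-k}(F)=(-1)^r\gamma(S,S')^{-k}\chi_c(-n)^kN^{-1/2}\sum_x\chi_c(x)^k\psi(x).$$

*Proof.* The entries of $D_{-k}(F)$ are $N^{-1/2}\sum_{\varepsilon\in\mu_n}\varepsilon^k\psi(\varepsilon ss')$. Multiplying one representative by $\zeta$ multiplies both sides of the assertion by $\zeta^{-k}$. So we may choose $S$ and $S'$ as we like.

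First let $\mathcal O/c=\mathbb F_q$ be a field. Put $h=(q-1)/n$ and take $S'=S$. Wilson's theorem gives $(\prod_Ss)^n=\pm1$, so $\gamma=\gamma(S,S)$ is defined. Write $g(\rho)=\sum_{x\ne0}\rho(x)\psi(x)$, and choose a character $\rho$ of $\mathbb F_q^\times$ with $\rho(\varepsilon)=\varepsilon^k$ on $\mu_n$. Then $\rho^h=\chi_c^k$.

Multiply row $s$ by $\rho(s)$ and column $s'$ by $\rho(s')$. The result is a group determinant for $\mathbb F_q^\times/\mu_n$. If $\epsilon$ is the sign of inversion on this group, we get
$$D_{-k}(F)=\epsilon\,q^{-h/2}\gamma^{-k}\prod_{\eta^h=1}g(\rho\eta).$$
In weight $0$ the nontrivial characters $\eta$ contribute in the same way. On the span of the indicator functions of $\{0\}$ and $\mathbb F_q^\times$, the operator $\sqrt q\,F$ has determinant $-1-(q-1)=-q$. Hence
$$D_0(F)=-\epsilon\,q^{(1-h)/2}\prod_{\eta^h=1,\ \eta\ne1}g(\eta).$$
The Hasse–Davenport product relation [BEW, Ch. 11] states that
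$$\prod_{\eta^h=1}g(\rho\eta)=\rho(h)^{-h}g(\rho^h)\prod_{\eta^h=1,\ \eta\ne1}g(\eta).$$
Since $h=-1/n$ in $\mathbb F_q$, the assertion follows. This computation applies to the residue field of any prime not dividing $\ell$.

In general, choose representatives $S_i$ in each $(\mathcal O/\mathfrak p_i)^\times$. Let $S=S'$ consist of the elements whose first nonzero component lies in the corresponding $S_i$. Since $N\mathfrak p_i\equiv1\pmod n$, we have $\gamma(S,S)=\prod_i\gamma(S_i,S_i)$.

On each factor, relabel the columns by the involution $\varepsilon s\mapsto\varepsilon^{-1}s$, for $s\in S_i$, fixing $0$. This preserves $S$ and turns $F$ into a tensor product of $G$-automorphisms $F_i$. The tensor product of all the spaces other than the $i$-th is a trivial representation plus copies of the regular representation. The regular copies contribute equally to all weights. So $F_i\otimes1$ has the same $\Delta_{-k}$ as $F_i$, and $\Delta_{-k}(F)=\prod_i\Delta_{-k}(F_i)$. The Gauss sum factors in the same way. ∎

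## 3. A unitary deformation of the Fourier matrix

In §§3–5 we assume (H), and put $N=N_{K/\mathbb Q}(c)$.

### Linear algebra

Identify $\mathbb R^n$ with $\mathbb R[X]/(X^n-1)$, so that $X$ is the cyclic shift. Write $c=1+\lambda^2b(\zeta)$ with $b\in\mathbb Z[X]$. Then $C$ is multiplication by $(1-X^{n/\ell})^2b(X)$. Indeed, this polynomial takes the value $\sigma_a(c)-1$ at $\zeta^a$ if $\ell\nmid a$, and the value $0$ otherwise. Let $C_1$ be multiplication by $(1-X^{n/\ell})b(X)$.

The matrices $C$, $C^T$ and $C_1$ have the same kernel, the vectors that are constant on each coset of $H$. Let $\alpha^\perp$ denote the component of $\alpha$ orthogonal to this kernel. By (H) there is $\delta>0$ with
$$\langle\alpha,C\alpha\rangle\ge\delta|\alpha^\perp|^2.\tag{3}$$
Let $\mathcal L$ be the lattice of integer vectors orthogonal to $\ker C$. It contains the rows of $C_1$.

Let $C_I$ be the principal submatrix on $I$, and put $d_I=\det C_I$, with $d_\emptyset=1$. By (3), $d_I>0$ for admissible $I$. For other $I$ we have $d_I=0$. The points of $P_I$ correspond bijectively to the solutions $\beta\in(\mathbb R/\mathbb Z)^I$ of $C_I\beta\equiv(\frac12,\dots,\frac12)$. Therefore
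$$|P_I|=d_I,\qquad\sum_Id_I=\det(1+C)=N.$$

Define $P'_I$ as in (1), with $C^T$ in place of $C$. The reflection $j\mapsto-j$ of coordinates carries $P'_I$ onto $P_{-I}$. Form the disjoint unions
$$Y=\bigsqcup_IP_I,\qquad Y'=\bigsqcup_IP'_I$$
over admissible $I$, and call $I$ the *type* of a point of $P_I$ or $P_I'$.

We have $P_\emptyset=\{0\}$ and $XP_I=P_{I+1}$. Every nontrivial subgroup of $\mathbb Z/n$ contains $H$, so translation acts freely on the nonempty admissible sets. Thus $Y$ and $Y'$ are $G$-sets as in §2. We use the representatives
$$S=\bigsqcup_{I\in\mathcal R}P_I,\qquad S'=\bigsqcup_{I\in\mathcal R}P'_I.$$

### Deformed division values

For $-1<t<1$, consider the following equations in $x,y\in(\mathbb C^\times)^n$:
$$y_j=\frac{x_j+t}{1+tx_j},\qquad x_i\prod_jy_j^{C_{ij}}=1.\tag{4}$$
The numbers $\log|x_j|$ and $\log|y_j|$ have the same sign, and $\log|x|=-C\log|y|$. By (3), every solution has $|x_j|=|y_j|=1$.

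Let $\phi_t$ be the increasing diffeomorphism of $\mathbb R$ with $\phi_t(0)=0$ such that $x=e(\theta)$ gives $(x+t)/(1+tx)=e(\phi_t(\theta))$. It fixes $\frac12\mathbb Z$, and
$$\phi_t'(\theta)=|\omega(x)|^2,\qquad\text{where}\quad\omega(x)=\sqrt{1-t^2}\,\frac{x}{x+t}.$$
Apply $\phi_t$ coordinatewise and put $\Phi_t(\theta)=\theta+C\phi_t(\theta)$. Its Jacobian is
$$J=\sum_Id_I\prod_{j\in I}|\omega(x_j)|^2>0.$$
The map $\Phi_t$ differs from $1+C$ by a bounded function. So it is a proper local diffeomorphism of $\mathbb R^n$, hence a diffeomorphism.

It follows that (4) has exactly $N$ solutions, given by
$$x^\nu(t)=e(\Phi_t^{-1}(\nu)),\qquad\nu\in\mathbb Z^n/(1+C)\mathbb Z^n.$$
They are real analytic in $t$. The solution $\nu=0$ is $x=y=(1,\dots,1)$.

For a smooth function $f$ on the torus, expand the push-forward of $f\,d\theta$ under $\Phi_t$ in a Fourier series and evaluate at $0$. In multi-index notation this gives
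$$\sum_{\text{solutions of (4)}}\frac fJ=\sum_{A\in\mathbb Z^n}\int_{(\mathbb R/\mathbb Z)^n}f\,x^Ay^{C^TA}\,d\theta.\tag{5}$$

For $m\in Y'$ of type $I$, put
$$f_m=y^m\prod_{j\in I}\omega(x_j).$$
For $\mu\in\mathcal L$, define a matrix $T_\mu(t)$ indexed by $Y'\times Y'$ by
$$T_\mu(t)_{m',m}=\sum_{\text{solutions of (4)}}y^\mu f_m\overline{f_{m'}}/J.$$

**Lemma 5.** *The entries of $T_\mu(t)$ are polynomials in $t$ and $\sqrt{1-t^2}$. Moreover $T_0(t)$ is the identity.*

*Proof.* Write $m=u+C^Tv$ and $m'=u'+C^Tv'$ as in (1), with types $I$ and $I'$. By (5),
$$T_\mu(t)_{m',m}=\sum_{A\in\mathbb Z^n}\prod_j\int_0^1x^{A_j}y^{B_j}\,\omega^{[j\in I]}\,\overline\omega^{[j\in I']}\,d\theta,\tag{6}$$
where $B=\mu+m-m'+C^TA$ and the brackets are indicators. Put
$$\alpha=A+v-v',\qquad\eta=B-(u-u')=\mu+C^T\alpha.$$

A function that is holomorphic on the closed unit disc and vanishes at $0$ has mean zero on the circle, as does its conjugate. This gives necessary conditions for the $j$-th integral to be nonzero.

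* **$j\notin I\cup I'$.** We need $A_j=0$ or $A_jB_j<0$. Here $\alpha_j=A_j$ and $|\eta_j-B_j|<1$. So $\alpha_j=0$ or $\alpha_j\eta_j<0$.
* **$j\in I\cap I'$.** Use $y$ as the variable, with $x=(y-t)/(1-ty)$. We need $B_j=0$ or $A_jB_j<0$. Here $\eta_j=B_j$ and $|\alpha_j-A_j|<1$. So $\eta_j=0$ or $\alpha_j\eta_j<0$.
* **$j\in I\setminus I'$.** We have
$$\omega=\frac{\sqrt{1-t^2}\,x}{y(1+tx)},\qquad\overline\omega=\frac{\sqrt{1-t^2}}{1+tx}.$$
So the integral vanishes if $A_j\ge0$ and $B_j\ge1$, and also if $A_j\le-1$ and $B_j\le0$. Here $\alpha_j\in[A_j,A_j+1)$ and $\eta_j\in[B_j-1,B_j)$. Thus we need either $\alpha_j\ge0>\eta_j$ or $\alpha_j<0\le\eta_j$.
* **$j\in I'\setminus I$.** By conjugation, we need either $\alpha_j\le0<\eta_j$ or $\alpha_j>0\ge\eta_j$.

Consider a nonzero term of (6). Then $\alpha_j\eta_j\le0$ for all $j$. Furthermore, when $\eta_j=0$, the inequality $\alpha_j>0$ forces $j\in I'$, and $\alpha_j<0$ forces $j\in I$.

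The vector $\eta$ has sum zero on each coset of $H$. If $\alpha$ were positive on a whole coset, then $\eta$ would vanish there, and the coset would lie in $I'$. This contradicts admissibility. Likewise $\alpha$ is not negative on a whole coset. By (3) and $\langle\alpha,\eta\rangle\le0$ we also have
$$\delta|\alpha^\perp|^2\le-\langle\alpha,\mu\rangle\le|\alpha^\perp||\mu|.$$
These facts together bound $\alpha$. Hence (6) is a sum over a finite set of $A$ that is independent of $t$.

Each integral, after conjugation if necessary, is a Taylor coefficient of $y^d$ or $\sqrt{1-t^2}\,y^d/(1+tx)$ in the variable $x$, or of $x^d$ in the variable $y$, with $d\ge0$. This proves the first assertion.

If $\mu=0$, then $\alpha^\perp=0$. So $\alpha$ is constant on cosets, and therefore $\alpha=\eta=0$. The last two cases above cannot occur, so $I=I'$. The integer vectors $A=v'-v$ and $B=u-u'$ then have entries of absolute value less than $1$, so they vanish. Thus $m=m'$, and the one remaining term equals $1$. ∎

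At $t=0$ we have $\omega=1$ and $y=x$, so the $f_m$ are characters of $(1+C)^{-1}\mathbb Z^n/\mathbb Z^n$. By Lemma 5 they are distinct. Hence $Y'$ is a complete system of residues modulo $1+C^T$. By reflection, $Y$ is one modulo $1+C$.

We can therefore label the solutions of (4) by $Y$. Lemma 5 says that
$$U_t(\nu,m)=(f_m/\sqrt J)(x^\nu(t))\qquad(\nu\in Y,\ m\in Y')$$
is an invariant unitary matrix.

## 4. Dividing by the radical

Put
$$\kappa=\frac{1-t}{1+t},\qquad p_a(t)=1+\kappa\,(\sigma_a(c)-1).$$
For $-1<t<1$ each $p_a$ has positive real part. The value of $J$ at the solution $\nu=0$ is $J_0=\det(1+\kappa C)=\prod_ap_a$.

**Proposition 6.** *For $k\not\equiv0\pmod n$, the function*
$$Q_k(t)=\Delta_k(U_t)\prod_ap_a(t)^{1/2-\{ka'/n\}}$$
*is constant on $(-1,1)$.*

*Proof.* Let $W$ be the matrix $(f_m(x^\nu(t)))$. Since $J$ is constant on $G$-orbits, $\Delta_k(U_t)=J_0^{1/2}\Delta_k(W)$. Hence
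$$Q_k=\Delta_k(W)\prod_ap_a^{1-\{ka'/n\}}.\tag{7}$$

**Step 1: Galois invariance.** The system (4) has at most $N$ solutions over an algebraic closure of $\mathbb C(t)$. Otherwise $N+1$ of them would specialize to distinct solutions at some $t\in(-1,1)$. So the system is zero-dimensional, and our $N$ analytic solutions are algebraic and are all the solutions.

Their coordinates, together with $\sqrt{1-t^2}$, generate a finite Galois extension $E$ of $\mathbb C(t)$. An automorphism of $E/\mathbb C(t)$ permutes the solutions, commuting with $X$ and fixing $\nu=0$. It may also multiply each column of $W$ of type $I$ by $(-1)^{|I|}$, which does not affect $\Delta_k$. So it multiplies $\Delta_k(W)$ by an $n$-th root of unity. Thus $Q_k^n\in\mathbb C(t)$.

**Step 2: localization.** Let $\operatorname{val}$ be a valuation of $E$ above a point $t_0\in\mathbb C\setminus\{\pm1\}$. Let $\mathcal V$ be its valuation ring, with maximal ideal $\mathfrak m$ and residue field $\mathbb C$. We shall prove
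$$\operatorname{val}\Delta_k(W)=\sum_a\big(\{ka'/n\}-1\big)\operatorname{val}p_a.\tag{8}$$

Regard $x_j$, $y_j$, $f_m$ and $J$ as elements of the algebra $E^Y$. Let $M$ be the $\mathcal V$-span of the $f_m$. Let $\widetilde M$ be the $\mathcal V$-span of the functions
$$\widetilde f_m=y^{-m}\prod_{j\in I}\frac{\sqrt{1-t^2}}{1+tx_j},$$
which equal $\overline{f_m}$ for $-1<t<1$. The identities of Lemma 5 hold in $E$. So $M$ and $\widetilde M$ are dual lattices for the bilinear form $\sum_Yfg/J$, and both are stable under multiplication by $y^\mu$ for $\mu\in\mathcal L$. Both are $G$-stable and contain $f_0=1$.

Put
$$w_i=\prod_jy_j^{-(C_1)_{ij}},\qquad\text{so that}\quad x_i=w_i/w_{i-n/\ell}.\tag{9}$$
The ring $R=\mathcal V[w_i^{\pm1}]\subset E^Y$ preserves both lattices. It is therefore finite over $\mathcal V$, and lies in $\mathcal V^Y$.

Partition $Y$ into classes according to the value of $w$ modulo $\mathfrak m$. The kernels of evaluation at points in different classes are comaximal in $R$. By the Chinese remainder theorem, $R$ contains the indicator function of each class. Hence $M$ and $\widetilde M$ split as direct sums over the classes.

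Let $Y_0$ be the class of $0$. A class with nontrivial stabilizer is fixed by $X^{n/\ell}$. On such a class (9) gives $x\equiv1$. Since $t_0\ne-1$, it follows that $y\equiv1$, and so $w\equiv1$. Thus $G$ permutes the classes other than $Y_0$ freely.

Now $\operatorname{val}D_k(W)$ is the valuation of the determinant of any basis of the weight $k$ part of $M$, in the coordinates of §2. It does not depend on the choice of representatives. The freely permuted classes contribute equally for all weights. So only $Y_0$ contributes to (8).

**Step 3: the class $Y_0$.** Restrict all functions to $Y_0$. Put $\xi_j=x_j-1$ and $R_0=\mathcal V[\xi_j:j\in\mathbb Z/n]$. This is a finite local $\mathcal V$-algebra in which $x_j+t$ and $1+tx_j$ are units. So it contains every $f_m$ and $\widetilde f_m$. Conversely, $M$ and $\widetilde M$ contain $1$ and are stable under the $x_j$. Hence both restrict to $R_0$. In particular, $R_0$ is self-dual.

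Let $\mathfrak a\subset R_0$ be the ideal generated by the $\xi_j$. We have $y_j\equiv1+\kappa\xi_j\pmod{\mathfrak a^2}$, so (4) gives $(1+\kappa C)\xi\equiv0\pmod{\mathfrak a^2}$. The function $z_a=\sum_j\zeta^{aj}\xi_j$ has weight $a$, and we obtain
$$p_az_a\in\mathfrak a^2\quad(\ell\nmid a),\qquad z_a\in\mathfrak a^2\quad(\ell\mid a).$$

The conjugates of $c$ are distinct, so at most one $p_a$ vanishes at $t_0$. Fix $a\in(\mathbb Z/n)^\times$ such that all the other $p_b$ are units, and put $z=z_a$. Then $z$ generates the maximal ideal of the Artinian local $\mathbb C$-algebra $R_0/\mathfrak mR_0$. By Nakayama's lemma, $R_0=\mathcal V[z]$.

Thus $z$ separates the points of $Y_0$. Write its values as $0$ and $\zeta^i\tau_j$, with $i\in\mathbb Z/n$ and $1\le j\le s$, where $s=0$ is allowed. Put $\Pi=\prod_j\tau_j$. The functions $1,z,\dots,z^{ns}$ form a basis of $R_0$.

We compute in two ways the elements of $R_0$ supported at the point $0$. They are the $\mathcal V$-multiples of $\prod_j(z^n-\tau_j^n)$, so their values at $0$ form $\Pi^n\mathcal V$. By self-duality these values form $J_0\mathcal V$. Therefore
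$$n\operatorname{val}\Pi=\operatorname{val}J_0=\operatorname{val}p_a.$$

Put $\rho=n\{ka'/n\}$, and let $D$ be the Vandermonde determinant of the $\tau_j^n$. The weight $k$ part of $R_0$ has basis $z^{\rho+ni}$ for $0\le i<s$, with determinant $\pm\Pi^\rho D$. The weight $0$ part has basis $z^{ni}$ for $0\le i\le s$, with determinant $\pm\Pi^nD$. The quotient has valuation $(\rho/n-1)\operatorname{val}p_a$. This proves (8).

**Step 4: complex conjugation.** By (7) and (8), $Q_k^n$ is a constant times $(1-t)^i(1+t)^j$ for some integers $i,j$. For $-1<t<1$, the matrix $U_t$ is unitary and $p_{-a}=\overline{p_a}$. The exponent $\frac12-\{ka'/n\}$ is odd in $a$. Hence $|Q_k(t)|=1$, which forces $i=j=0$. Since $Q_k$ is continuous, it is constant. ∎

## 5. The limit $t\to1$, and the proof of Theorem 1

**Proposition 7.** $\displaystyle\lim_{t\to1}\Delta_k(U_t)=1$.

*Proof.* **The solutions.** Let $\nu=\theta+C\beta\in P_I$ as in (1). Put $\theta(t)=\Phi_t^{-1}(\nu)$ and $\beta(t)=\phi_t(\theta(t))$. These are bounded, since $|\phi_t(s)-s|\le\frac12$. Let $(\theta^*,\beta^*)$ be a limit point as $t\to1$.

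The function $\phi_t$ tends to the nearest-integer function, locally uniformly off $\frac12+\mathbb Z$. So each $(\theta_j^*,\beta_j^*)$ lies on the increasing staircase obtained from the graph of that function by filling in the jumps. Each $(\theta_j,\beta_j)$ lies on it too. Hence $\langle\theta^*-\theta,\beta^*-\beta\rangle\ge0$.

But $\theta^*-\theta=-C(\beta^*-\beta)$, so (3) gives $\beta^*-\beta\in\ker C$. Therefore, for $\mu\in\mathcal L$, the value of $y^\mu$ at the solution $\nu$ tends to $e(\langle\mu,\beta\rangle)$. Let $L_\mu$ be the diagonal matrix, indexed by $Y$, of these limits.

**A model for the limit.** Define an invariant matrix $U_1$ by
$$U_1(\nu,m)=d_I^{-1/2}e(\langle m,\beta\rangle)$$
if $\nu$ and $m$ have the same type $I$, and by $0$ otherwise. We claim that
$$\lim_{t\to1}T_\mu(t)=U_1^*L_\mu U_1.\tag{10}$$

We pass to the limit in the finite sum (6).

- For $j\notin I\cup I'$, we have $y\to1$ almost everywhere, and the integral tends to $[A_j=0]$.
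- For $j\in I\cap I'$, use the variable $y$. Then $x\to-1$ almost everywhere, and the integral tends to $(-1)^{A_j}[B_j=0]$.
- In the mixed cases the integral tends to $0$, because $\|\omega\|_2=1$ and $\omega\to0$ locally uniformly off $x=-1$.

So the limit is zero unless $I=I'$ and $(\mu+m-m')_I=-C_I^TA$ for some $A\in\mathbb Z^I$. In that case it is $(-1)^{\sum A_j}$. For $I=I'$, orthogonality of characters shows that this is the mean of $e(\langle\mu+m-m',\beta\rangle)$ over the solutions of $C_I\beta\equiv(\frac12,\dots,\frac12)$. This proves (10).

Taking $\mu=0$ shows that $U_1$ is unitary. It is block diagonal by type, and its block of type $\emptyset$ is $1$. Our choice of $S$ and $S'$ gives $\Delta_k(U_1)=1$.

**Comparison.** Let $U$ be any limit point of $U_t$ in the unitary group. By (10), $U^*L_\mu U=U_1^*L_\mu U_1$. So the invariant matrix $V=UU_1^{-1}$ commutes with every $L_\mu$. It is therefore block diagonal for the partition of $Y$ by the limiting value $e(-C_1\beta)$ of $w$.

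For $\nu$ of nonempty type $I$ and $i\in I$, this value satisfies $w_i/w_{i-n/\ell}=e(\theta_i)=-1$. So its $G$-orbit is free. Thus $\{0\}$ is one block of $V$, and the other blocks are permuted freely. Also
$$V(0,0)=U(0,0)=\lim_{t\to1}J_0^{-1/2}=1.$$
Hence $\Delta_k(V)=1$, and $\Delta_k(U)=\Delta_k(V)\Delta_k(U_1)=1$. The proposition follows by compactness of the unitary group. ∎

**Proof of Theorem 1.** Since $p_a(t)\to1$ as $t\to1$, Propositions 6 and 7 give $Q_{-k}(0)=1$. As $p_a(0)=\sigma_a(c)$, this reads
$$\Delta_{-k}(U_0)=\prod_a\sigma_a(c)^{1/2-\{ka'/n\}}.\tag{11}$$

The map $\nu\mapsto\nu(\zeta)$ induces a surjection $\mathbb Z^n/(1+C)\mathbb Z^n\to\mathcal O/c$ between groups of order $N$. So it identifies $Y$ with $\mathcal O/c$. Likewise $m\mapsto m(\zeta^{-1})$ identifies $Y'$ with $\mathcal O/c$. The shift $X$ becomes multiplication by $\zeta$ and by $\zeta^{-1}$ respectively. The elements of $S$ and $S'$ become exactly the factors of (2). Hence $\gamma(c)$ is defined and equals $\gamma(S,S')$.

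Parseval's identity on $\mathbb Z/n$ gives
$$\langle m,(1+C)^{-1}\nu\rangle-\langle m,\nu\rangle=\operatorname{Tr}\Big(\nu(\zeta)\,m(\zeta^{-1})\,\frac{1-c}{nc}\Big).$$
So $U_0$ is the matrix $F$ of §2 for the character
$$\psi(x)=e\Big(\operatorname{Tr}\frac{x(1-c)}{nc}\Big).$$
This character is nontrivial on each factor of $\mathcal O/c$, because $U_0$ is invertible. Since $\psi(nx)=e(\operatorname{Tr}(x/c))$, we have
$$\sum_x\chi_c(x)^k\psi(x)=\chi_c(n)^kg_k(c).$$
Lemma 4 now gives
$$\Delta_{-k}(U_0)=(-1)^r\gamma(c)^{-k}\chi_c(-n^2)^kN^{-1/2}g_k(c).$$
Compare this with (11), and use $N^{1/2}=\prod_a\sigma_a(c)^{1/2}$. ∎

## 6. General primes

We use the following form of Hecke's equidistribution theorem [He]. In a number field $L$, fix a modulus, an ideal $\mathfrak a$ prime to it, an invertible residue class, and a nonempty open cone in $L\otimes\mathbb R$. Then there are infinitely many primes of degree one of the form $\beta\mathfrak a$, with $\beta\in L^\times$ in that class and that cone. By narrowing the cone, we may require all conjugates of $\beta$ to be as large as we wish.

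**Proof of Corollary 2.** Fix integral representatives $\mathfrak a$, prime to $\ell$, of the ideal classes of $K$. By Dirichlet's unit theorem there is $\delta_0>0$, depending only on $n$, such that every $\mathfrak p\nmid n$ satisfies $\mathfrak{pa}=(\alpha)$ for some such $\mathfrak a$ and some $\alpha$ with all $|\sigma_a(\alpha)|\ge\delta_0$.

Cover the torus of arguments at the complex places by finitely many open boxes of side less than $\pi/3$. For each $\mathfrak a$, each invertible class modulo $\lambda^2$, and each box, choose two primes $\beta\mathfrak a$ of degree one such that:

- $\beta^{-1}$ lies in the class, and its arguments lie in the box;
- all $|\sigma_a(\beta)|>2/\delta_0$;
- the two residue characteristics differ from each other and from $\ell$.

Let $\mathcal Q_n$ be the set of chosen primes.

Given $\mathfrak p$, take the class and a box belonging to $\alpha$. Of the two corresponding primes, take $\mathfrak q=\beta\mathfrak a$ with residue characteristic different from that of $\mathfrak p$. Then $c=\alpha\beta$ generates $\mathfrak{pq}$, and $c\equiv1\pmod{\lambda^2}$. Each conjugate of $c$ has modulus greater than $2$ and argument in $(-\pi/3,\pi/3)$, so its real part exceeds $1$. An automorphism fixing $c$ fixes the completely split prime $\mathfrak q$, so it is trivial. Thus (H) holds.

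Finally, write $1/c=u+v$ with $u\in\mathfrak p^{-1}$ and $v\in\mathfrak q^{-1}$. Then
$$g_k(c)=\sum_{x\bmod\mathfrak p}\chi_{\mathfrak p}(x)^ke(\operatorname{Tr}ux)\cdot\sum_{x\bmod\mathfrak q}\chi_{\mathfrak q}(x)^ke(\operatorname{Tr}vx).$$
The second factor is one of finitely many nonzero constants. The first is a Gauss sum at $\mathfrak p$, and changing its additive character multiplies it by a known value of $\chi_{\mathfrak p}$. ∎

**Proof of Corollary 3.** After multiplying by a power of $\zeta$, we may assume that the generator $\pi$ is congruent to a rational integer modulo $\lambda^2$. Since $\mathfrak p$ splits completely, no conjugate of $\pi$ is purely imaginary.

Apply Hecke's theorem in the real subfield. It gives a prime element $\varrho$, prime to $2np$, with $\pi\varrho\equiv1\pmod{\lambda^2}$ and $\sigma_a(\varrho)\operatorname{Re}\sigma_a(\pi)>1$ for all $a$. The element $\pi\varrho$ is squarefree. An automorphism fixing it fixes $\mathfrak p$, so (H) holds. The Chinese remainder theorem gives
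$$g_k(\pi\varrho)=\chi_\pi(\varrho)^k\chi_\varrho(\pi)^kg_k(\pi)g_k(\varrho).$$

It remains to evaluate $g_k(\varrho)$. The ring $\mathcal O/\varrho$ is a plane over the field $\mathbb F_q=\mathbb Z[\zeta+\zeta^{-1}]/\varrho$. The nontrivial character $\chi=\chi_\varrho^k$ has odd order and satisfies $\chi(\bar x)=\overline{\chi(x)}$. So it is trivial on $\mathbb F_q^\times$ and on $\zeta-\zeta^{-1}$. The additive character is trivial on the line $\mathbb F_q(\zeta-\zeta^{-1})$, and on no other line through $0$. Summing line by line gives
$$g_k(\varrho)=q-\sum_{\text{lines }L}\chi(L)=q=N_{K/\mathbb Q}(\varrho)^{1/2}.\qquad∎$$

## 7. A quintic example

Take $n=5$ and $\pi=2+\zeta-\zeta^2-\zeta^4$. It has norm $71$ and satisfies (H), and $\zeta\equiv57\pmod\pi$. The first column of $C$ is $(1,1,-1,0,-1)$. Take for $\mathcal R$ the nonempty proper subsets with sum zero.

| $I$ | $\nu(\zeta)\bmod\pi$ for $\nu\in P_I$ |
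|---|---|
| $\{0\}$ | 13 |
| $\{1,4\}$ | 51 |
| $\{2,3\}$ | 17, 24 |
| $\{0,1,4\}$ | 4, 52 |
| $\{0,2,3\}$ | 21, 25, 50 |
| $\{1,2,3,4\}$ | 8, 12, 27, 44, 59 |

The product of these fourteen residues is $-1$ modulo $71$, so $\gamma(\pi)=1$. We have $\operatorname{Tr}(1/\pi)=74/71$ and $\chi_\pi(74)=\chi_\pi(-25)=\zeta^2$. Theorem 1 gives
$$\sum_{x=1}^{70}\chi_\pi(x)e(x/71)=-\pi^{4/5}\,\sigma_2(\pi)^{2/5}\,\sigma_3(\pi)^{3/5}\,\sigma_4(\pi)^{1/5}.$$
Evaluated directly, both sides equal $-8.40-0.70i$ to two decimal places.
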